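\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Lagrangian densities of linear hypergraphs]{The Lagrangian densities of large $r$-uniform linear hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Lagrangian density of every sufficiently large linear hypergraph, in every uniformity. If $r\ge3$ and $t$ is large, then an $r$-uniform hypergraph whose Lagrangian exceeds that of the complete hypergraph on $t-1$ vertices contains every $r$-uniform linear hypergraph on $t$ vertices. This proves a conjecture of Yan and Peng. By moving weights at an optimal vector, we obtain a metric on the vertices, which reduces the conjecture to two embedding problems. As applications, we find the Tur\'an densities of all large Steiner systems $S(2,r,t)$, including the projective geometries $PG_m(q)$ for every $q$ and all large $m$. A sharp bound on the spectral radii of hypergraphs without such a system is also given.
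\end{abstract}

\maketitle

\section{Introduction}

The maximum of the polynomial form of a hypergraph carries much information about its structure. For an $r$-uniform hypergraph ($r$-graph) $G$, the form is $\sum_{e\in E(G)}x^e$, where $x^e=\prod_{v\in e}x_v$. Its maximum over nonnegative vectors with $\|x\|_r=1$ is $\rho(G)/r$, where $\rho(G)$ is the adjacency spectral radius \cite{CD}. Its maximum over nonnegative vectors with $\|x\|_1=1$ is the \emph{Lagrangian} $\lambda(G)$.

The \emph{Lagrangian density} $\pi_\lambda(F)$ of an $r$-graph $F$ is the supremum of $r!\lambda(G)$ over all $F$-free $r$-graphs $G$. If $F$ has $t$ vertices, then $\pi_\lambda(F)\ge r!\lambda(K_{t-1}^r)$, and $F$ is called \emph{$\lambda$-perfect} when equality holds.

In 1965, Motzkin and Straus \cite{MS} showed that all graphs are $\lambda$-perfect. In 1989, Sidorenko \cite{Sid} obtained $\lambda$-perfect hypergraphs by enlarging trees. For $r=3$, Hefetz and Keevash \cite{HK} treated the matching with two edges, Jiang, Peng and Wu \cite{JPW} all matchings, and Wu and Peng \cite{WP} short loose paths. In 2018, Yan and Peng \cite[Conjecture 1.5(1)]{YP} conjectured that, for every $r\ge3$, all sufficiently large linear $r$-graphs are $\lambda$-perfect. Further $3$-uniform examples appear in \cite{YP,YP2}. The size condition is necessary: the Fano plane \cite{dCF} and, for $r\ge4$, the matching with two edges \cite{BNY} are not $\lambda$-perfect.

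The densest linear $r$-graphs are the Steiner systems $S(2,r,t)$. For them $\pi_\lambda$ equals the Tur\'an density $\pi$, so the conjecture contains a family of Tur\'an problems. In 2005, Keevash \cite{Kee} studied this problem for the points and lines of the projective geometry $PG_m(q)$, and gave lower and upper bounds. Other bounds are due to Cioab\u a \cite{Cio}, Zhang and Ge \cite{ZG}, and Dash and Majumder \cite{DM}; see also the general upper bound of Chen, Hou and Liu \cite{CHL}. In these works the only projective geometry whose density is known exactly is the Fano plane \cite{dCF}.

We prove the conjecture for all $r$. Our main results are as follows.

\begin{theorem}\label{main}
For every $r\ge3$ there is $t_0(r)$ such that every linear $r$-graph $F$ on $t\ge t_0(r)$ vertices satisfies
\[
\pi_\lambda(F)=r!\lambda(K_{t-1}^r)=\prod_{i=1}^{r-1}\Big(1-\frac{i}{t-1}\Big).
\]
\end{theorem}

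\begin{theorem}\label{steiner}
Let $F$ be a Steiner system $S(2,r,t)$ with $t\ge t_0(r)$, and let $G$ be an $F$-free $r$-graph on $n$ vertices. Then
\[
|E(G)|\le \frac nr\,\rho(G)\le\binom{t-1}{r}\Big(\frac n{t-1}\Big)^r ,
\]
and both equalities are attained whenever $t-1$ divides $n$. In particular, for every prime power $q$ and all large $m$,
\[
\pi(PG_m(q))=\prod_{i=1}^{q}\Big(1-\frac{i}{q+q^2+\dots+q^m}\Big).
\]
\end{theorem}

Our use of an optimal vector resembles the method of Li, Shao and Qi \cite{LSQ} for extremal supertrees. They move edges between vertices, evaluate the change of the form at the extremal vector, and use the eigenvalue equations to obtain structure. We work on the simplex, where moving the weight of $v$ to $u$ amounts to replacing the edges at $v$ by copies of those at $u$. The move between two vertices is classical for Lagrangians \cite{MS,FR}. Moves among three vertices show that the square root of the weighted codegree is a metric. We use it to select vertices that are far apart, and we recover any shortfall with small hyperstars.

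It then remains to embed $F$. The main obstacle, for $r\ge4$, is that three or more vertices may lie in very many non-edges, so that results on conflict-free matchings such as \cite{DP} do not apply. Lemma~\ref{girth} overcomes this. Its random process is a form of the R\"odl nibble, as in \cite{AKPSS}, and the reduction to large girth by sampling follows \cite{DP}. Pairs of vertices in many non-edges are treated in the spirit of the blow-up lemma \cite{KSS}.

Section~\ref{s2} collects notation and probabilistic tools. Section~\ref{s3} solves a selection problem of large girth. Sections~\ref{s4} and~\ref{s5} prove the two embedding results. In Section~\ref{s6} we study the moving of weights and prove Theorem~\ref{main}. Theorem~\ref{steiner} is deduced in the last section.

\section{Preliminaries}\label{s2}

A hypergraph is \emph{linear} if any two edges share at most one vertex. A \emph{hyperstar} consists of edges that contain a common center and are otherwise disjoint. Cycles are Berge cycles, of length at least two.

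Asymptotic notation refers to sequences with $t\to\infty$ and $r$ fixed. We call the vertices of $F$ \emph{rows}, its edges \emph{lines}, and the vertices of $G$ \emph{hosts}. A \emph{non-edge} is an $r$-set of hosts that is not an edge. The \emph{weight} of a set $S$ of at most $r$ hosts is
\[
w(S)=t^{|S|-r}\,\big|\{\text{non-edges containing }S\}\big| .
\]
Thus a non-edge has weight $1$. Double counting gives
\begin{equation}\label{dc}
\sum_{S'\supseteq S,\ |S'|=j}w(S')\le 2^rt^{j-|S|}w(S).
\end{equation}

We use the inequalities of Chernoff, Azuma and McDiarmid freely. We also need two forms of the local lemma.

\begin{lemma}[\cite{AS,LS}]\label{lll}
In each of the following situations, with positive probability none of the events occurs.

(1) Each event is determined by at most $m$ out of a set of independent variables, and the events involving any one variable have total probability at most $1/(4m)$.

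(2) Each event prescribes at most $m$ values of a uniformly random bijection, and the events involving any one element of the domain or range have total probability at most $1/(8m)$.
\end{lemma}

The next statement is the special case of \cite[Theorem 1.16]{DP} in which the bipartite graph is a disjoint union of stars.

\begin{theorem}[\cite{DP}]\label{dp}
For every $r$ there is $\alpha>0$ such that the following holds for large $D$. Let the vertices of a linear hypergraph be partitioned into classes of size at least $2D$. Suppose that every edge has between $3$ and $r$ vertices, from distinct classes, and that every vertex lies in at most $\alpha D^{j-1}\log D$ edges of size $j$, for each $j$. Then some choice of one vertex from each class spans no edge.
\end{theorem}

The following lemma combines the counting argument of Rosenfeld \cite{Ros} and Wanless and Wood \cite{WW} with weighted witnesses, as in Harris and Srinivasan \cite{HS}.

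\begin{lemma}\label{count}
Consider finitely many discrete random variables, and a class of \emph{good} partial assignments that is closed under restriction and contains the empty assignment. Let $\beta>1$. Suppose that every variable $v$ has a family of events $\omega$, called \emph{witnesses}, with numbers $a_\omega,p_\omega\ge0$ and sets $\omega^+$ of variables, such that:

(1) whenever the values are good on a set $S$ but not on $S\cup\{v\}$, the witnesses of $v$ that occur satisfy $\sum a_\omega\ge1$;

(2) given any values outside $\omega^+$, the probability of $\omega$ is at most $p_\omega$;

(3) the witnesses of $v$ satisfy $\sum a_\omega p_\omega\beta^{|\omega^+|}\le1-1/\beta$.

\noindent Then the full assignment is good with positive probability.
\end{lemma}
\begin{proof}
Let $Z(S)$ be the probability that the values on $S$ are good. We prove $Z(S\cup\{v\})\ge Z(S)/\beta$ by induction on $|S|$. The inductive hypothesis gives $Z(S\setminus\omega^+)\le\beta^{|\omega^+|}Z(S)$. Hence
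\[
Z(S)-Z(S\cup\{v\})\le\sum a_\omega p_\omega Z(S\setminus\omega^+)\le(1-1/\beta)Z(S).\qedhere
\]
\end{proof}

\begin{lemma}\label{mark}
There is an absolute constant $C_0$ with the following property. Let finitely many events $\omega$ have weights $0<w_\omega\le\theta\le1$ and numbers $p_\omega$. Suppose that certain families of events, closed under taking subfamilies, are \emph{admissible}, and that each admissible family occurs with probability at most $\prod p_\omega$. For $A\ge10$, there is a rule for marking some of the occurring events such that $\PP(\omega\text{ is marked})\le C_0p_\omega w_\omega/A$, and every admissible family of unmarked occurring events has total weight at most
\[
2A\sum_\omega p_\omega w_\omega+C_0\sqrt\theta .
\]
\end{lemma}
\begin{proof}
Let class $i$ consist of the events with $2^{-i-1}<w_\omega\le2^{-i}$. Let $\mu_i$ be the sum of their $p_\omega$, and put $q_i=\lceil A\mu_i+2^{i/2}\rceil$. Mark the members of every admissible family of $q_i+1$ occurring events of class $i$. Such an event is marked with probability at most
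\[
p_\omega\mu_i^{q_i}/q_i!\le p_\omega(e/A)^{2^{i/2}}\le C_0p_\omega w_\omega/A.
\]
An unmarked admissible family has weight at most $\sum 2^{-i}q_i$, summed over $2^{-i}<2\theta$.
\end{proof}

\section{Systems of large girth}\label{s3}

\begin{definition}
A \emph{system of width $D$} consists of finitely many rows with $D$ \emph{options} each, a partition of all the options into \emph{columns}, and some $r$-sets of rows called lines. A column has at most one option in each row. Each line has a nonempty family of \emph{forbidden} transversals, a transversal being a choice of one option in each of its rows. Some lines $e$ have a specified \emph{kernel} $K_e$, a set of at least three options contained in every forbidden transversal of $e$. The other lines are \emph{loose}.

A \emph{solution} is a choice of one option in each row, from distinct columns, that contains no forbidden transversal. The \emph{girth} is that of the hypergraph on the rows formed by the lines and columns.
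\end{definition}

It is essential below that $\kappa$ does not depend on $K$.

\begin{lemma}\label{girth}
For all $C\ge1$ and $0<\varepsilon<1$ there is $\kappa>0$ such that, for every $K$, there is $g$ for which the following holds when $D$ is large. A system of width $D$ and girth greater than $g$ has a solution, provided that every column has at most $(1-\varepsilon)D$ options and every option $z$ satisfies:

(1) $z$ lies in at most $CD^{r-1}$ forbidden transversals;

(2) $z$ lies in at most $\kappa D^{r-1}$ forbidden transversals of loose lines;

(3) $\sum_{K_e\ni z}D^{1-|K_e|}\le K$.
\end{lemma}
\begin{proof}
Put $\eta=\varepsilon e^{-2C}/4$. Choose $\zeta$ small in terms of $r,C,\eta$, and then $\kappa$ small in terms of $\zeta$. Given $K$, put $\Lambda=4e^{2K}/(\zeta\varepsilon)$, choose $M$ large, and let $g=10M$.

For a partial transversal $S$ of a line $e$, let $w_e(S)$ be the proportion of its completions that are forbidden. The average of $w_e(S)$ over all $S$ on a given set of rows is $w_e(\emptyset)$. The sum of $w_e(\emptyset)$ over the lines through a row is at most $C$, and over the loose ones it is at most $\kappa$.

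\step{Step 1: A random process.}
Give each option, independently, a uniform time in $\{1,\dots,M\}$ and a uniform number in $[0,1]$. An option $z$ is \emph{blocked} if, before its time, an option in its row or column has been accepted, or all other members of a kernel containing $z$ have been accepted. Let $s(z,\tau)$ be the probability that $z$ is not blocked, given that its time is $\tau$. Put $p=(1-\zeta)/D$. Accept $z$ at its time $\tau$ if it is not blocked and its number is at most $p/s(z,\tau)$.

We show by induction on $\tau$ that $s(z,\tau)\ge1/\Lambda$. It follows that $z$ is accepted at time $\tau$ with probability exactly $p/M$. Call an option \emph{up} if its number is at most $\Lambda/D$, and \emph{down} otherwise. A down option is never accepted, and a kernel containing one has no effect. Conditioning on one option being down multiplies probabilities by at most $1+2\Lambda/D$. Acceptance is determined by the data within $M$ steps along rows, columns and kernels, and this neighborhood contains no cycle.

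Given that $z$ has time $\tau$, the process before $\tau$ has the same law as when $z$ is down. The row, the column and the kernels of $z$ then lead to disjoint subtrees, and so block $z$ independently. The row does so with probability at most $1-\zeta/2$, and the column with probability at most $1-\var\varepsilon/2$ where $\var$ denotes the factor $1$. The other members of a kernel $K_e$ are accepted independently, so it blocks $z$ with probability at most $D^{1-|K_e|}$. Thus $s(z,\tau)\ge(\zeta\varepsilon/4)e^{-2K}=1/\Lambda$.

\step{Step 2: Failing rows.}
For each row $i$, consider the events that $S$ is accepted, where $S$ is a nonempty partial transversal of a loose line $e\ni i$, avoiding $i$, with $0<w_e(S)<\zeta$. By the girth condition, such events on distinct lines are independent, with probabilities $D^{-|S|}$ at most. Apply Lemma~\ref{mark} to them, with weights $w_e(S)$ and $A=10$. A row \emph{fails} in the following cases:

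(a) it does not have exactly one accepted option, or an accepted option of it shares a column with another accepted option or lies in a fully accepted kernel;

(b) an accepted option of it belongs to a marked set, or to an accepted set $S$ on a loose line with $w_e(S)\ge\zeta$.

Two accepted options in one row or column have equal times, and so do two members of a fully accepted kernel. Hence (a) has probability at most $\zeta+O(\Lambda^r(K+1)/M)\le2\zeta$. Case (b) has probability at most $2^r\kappa(1/\zeta+rC_0)\le\zeta$.

Fix the accepted option in each row that does not fail. These options lie in distinct columns and contain no forbidden transversal. Let $S_{e,i}$ be the set of fixed options on $e\setminus\{i\}$. By Lemma~\ref{mark}, every row $i$ satisfies
\begin{equation}\label{loose}
\sum_{e\ni i\text{ loose}}w_e(S_{e,i})\le\kappa+20\cdot2^r\kappa+C_0\sqrt\zeta\le2C_0\sqrt\zeta .
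\end{equation}

\step{Step 3: Two estimates at every row.}
Fix a row $i$, and condition on the times and numbers of its options. Except with probability $e^{-D^{1/3}}$, at most $\sqrt D$ of them are up. Assume this.

Call an option $z$ of $i$ \emph{free} if no other option in its column is accepted, and no forbidden transversal of a line with $z\in K_e$ has all its other members accepted. The down options of $i$ are free independently. A line with $z\in K_e$ has $w_e(\{z\})\le D^{-2}$, and it prevents a down option $z$ from being free with probability at most $w_e(\{z\})$. So each down option is free with probability at least $(\varepsilon/2)e^{-2C}$. Consequently, except with probability $e^{-D^{1/3}}$,
\begin{equation}\label{free}
\text{row $i$ has at least $\eta D$ free options.}
\end{equation}

Next let $Y_i$ be the sum of the following terms. A line $e\ni i$ with a kernel contributes $w_e(S_{e,i})$ if some row of $e\setminus\{i\}$ fails. A column meeting $i$ contributes $D^{-2}$ for each failing row other than $i$ that it meets. Every term is at most $1/D$, because $K_e\not\subseteq S_{e,i}$.

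Call a term \emph{exposed} if its column or kernel contains an up option of $i$. The exposed columns contribute at most $D^{-1/2}$. An exposed line contributes at most the minimum of $1/D$ and $\sum_Sw_e(S)$, where $S$ runs over the partial transversals of up options on $e\setminus\{i\}$. These bounds are independent, and their total mean is at most $2^r\Lambda^rCD^{-1/2}$.

The unexposed terms are independent, since they depend on disjoint branches at $i$. The columns among them have total mean at most $4\zeta$. For an unexposed line $e$, take a row $a\in e\setminus\{i\}$ and a partial transversal $S\not\supseteq K_e$ avoiding $i$ and $a$. Choose $y\in K_e\setminus S$, in row $i$ if possible. Given that $y$ is down, the branches at the rows of $e\setminus\{i\}$ are independent. Therefore
\[
\PP(S\text{ is accepted and }a\text{ fails})\le4\zeta D^{-|S|}+(\Lambda/D)^{|S|+1}\le5\zeta D^{-|S|}.
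\]
So the unexposed lines have total mean at most $5r2^rC\zeta$. By Chernoff's inequality, except with probability $e^{-D^{1/3}}$,
\begin{equation}\label{Y}
Y_i\le\sqrt\zeta .
\end{equation}

Statements \eqref{free} and \eqref{Y} depend on $D^{O(M)}$ variables, and each variable affects $D^{O(M)}$ of them. By Lemma~\ref{lll}, some outcome satisfies both at every row.

\step{Step 4: Completion.}
In each failing row choose a free option, uniformly and independently. It shares no column with a fixed option. It completes no forbidden transversal with fixed options on a line that has a kernel. By \eqref{loose}--\eqref{Y}, all remaining violations involving a given row have total probability at most $\eta^{-r}(2C_0+1)\sqrt\zeta<1/(4r)$. Lemma~\ref{lll} gives a solution.
\end{proof}

\section{Embedding with spare vertices}\label{s4}

\begin{proposition}\label{spare}
Fix $0<c<1/10$ and let $t$ be large. Let $G$ have between $(1+c)t$ and $t/c$ vertices and at most $t^{r-1}/c$ non-edges. If every pair of hosts lies in at least $ct^{r-2}$ edges, then $G$ contains every linear $r$-graph $F$ on $t$ vertices.
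\end{proposition}
\begin{proof}
After deleting the hosts of largest weight and decreasing $c$, we may assume that $w(\{u\})=O(1/t)$ for all $u$. Put $\varepsilon=c/8$. We construct a system to which Lemma~\ref{girth} applies.

\step{Step 1: Constants and kernels.}
A constant $A=A(r,c)$ will appear in Step 4. Let $\kappa$ be given by Lemma~\ref{girth} for $4A/c$ and $\varepsilon/4$, and put $\kappa_0=\kappa/(4A)$. For $\theta>0$, choose $g$ and $D$ by that lemma with $K=4Ar2^r/(c\theta)$. Then choose an integer $L=L(\theta)$ much larger than $g$, $D$ and $1/\theta$.

Let $\theta_1=1$ and $\theta_{h+1}=L(\theta_h)^{-1/4}$. The subsets of a non-edge have weights in at most $2^r$ of the intervals $[\theta_{h+1},\theta_h)$. So for some $\theta=\theta_h$ with $h$ bounded, at most $\kappa_0t^{r-1}$ non-edges contain a set of size at least two with weight in $[L^{-1/4},\theta)$. Fix this $\theta$.

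Call a pair of hosts \emph{big} if its weight is at least $L^{-1/4}$. Each host lies in $O(L^{1/4})$ big pairs. We define the following families.

\begin{itemize}
\item $\cB$ consists of the non-edges containing no big pair.
\item For $3\le j\le r$, $\cK_j$ consists of the $j$-sets of weight at least $\theta$ all of whose proper subsets of size at least two have weight below $L^{-1/4}$.
\item $\cL$ consists of the members of $\cB$ containing no member of any $\cK_j$.
\end{itemize}

Each of these is a family $\cF$ of $j$-sets, for some $j$, with $|\cF|\le a_\cF t^{j-1}$. Here $a_\cB=1/c$, $a_{\cK_j}=2^r/(c\theta)$ and $a_\cL=\kappa_0$. By \eqref{dc}, a set $S$ lies in at most $2^r\theta^{-1}w(S)t^{j-|S|}$ members of $\cF$.

\step{Step 2: A reserve.}
Put each host into a set $R$ with probability $\nu=L^{-1/3}$. Let $\mu(u)=1/\nu$ for $u\in R$, and $\mu(u)=1$ otherwise. Define the $\mu$-degree of a set $S$ in $\cF$ as the sum of $\prod_{u\in B\setminus S}\mu(u)$ over the members $B\supseteq S$ of $\cF$. By McDiarmid's inequality, with high probability every set $S$ with $|S|\ge2$ and $w(S)<L^{-1/4}$ has $\mu$-degree at most $2^{2r+1}\theta^{-1}L^{-1/4}t^{j-|S|}$.

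Exclude the hosts that form a big pair with a member of $R$. Also exclude those whose $\mu$-degree in some $\cF$ exceeds $A_0a_\cF t^{j-2}$. If $A_0=A_0(r,c)$ is large, Markov's inequality lets us choose $R$ so that at least $(1+c/2)t$ hosts outside $R$, and at least $\nu t/2$ hosts in $R$, are not excluded.

\step{Step 3: Labels.}
Let $\gamma=(\log t)^{-10}$. Independently, give each row a uniformly random host as its \emph{label} with probability $\gamma$, and leave it \emph{blank} otherwise. To each pair of rows on no line, assign $r-2$ virtual rows of its own, labelled in the same way.

A pair of rows \emph{suits} a big pair $uv$ if the other $r-2$ rows of its line, or its virtual rows, carry labels that complete $uv$ to an edge. The probability $p_{uv}$ of this is at least $c^{r-1}\gamma^{r-2}$.

A labelled row is \emph{dead} if its label is repeated, or if it belongs to a set of at least two labelled rows on a line whose labels have weight at least $(\log t)^{-3}$. Let $U$ be the set of the other labelled rows. The labels embed $F[U]$ in $G$. With high probability the following four statements hold.

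(L1) For boundedly many distinct rows $i_1,\dots,i_d$ and big pairs $e_1,\dots,e_d$, there are $(1+o(1))t\prod_ap_{e_a}$ blank rows $i$ such that $i_ai$ suits $e_a$ for all $a$.

(L2) Only $o(\gamma^{r-2}t^2)$ pairs of rows lie on a line whose other rows are all labelled and include a dead row.

(L3) For each row $i$, we have $\sum_{e\ni i}\sum_Sw(S)=o(1)$, where $S$ runs over the nonempty sets of labels of rows in $e\cap U\setminus\{i\}$.

(L4) All but $o(t)$ hosts $u$ satisfy $\sum_e\sum_Sw(S\cup\{u\})=o(t)$, where $S$ runs over the nonempty sets of labels of rows in $e\cap U$, and $u\notin S$.

Indeed, in (L1) the relevant labels are distinct variables for all but $O(1)$ rows $i$, and each label affects $O(1)$ rows $i$. So McDiarmid's inequality applies. The expected number of dead rows is $O(\gamma^2t\log^3t)=o(\gamma t)$. Also every row lies on $O(\gamma^{r-3}t)$ lines with $r-3$ further labelled rows, and (L2) follows. The sum in (L3) is bounded by a sum of independent terms, one for each line, of size $O(\log^{-3}t)$ and total mean $O(\gamma)$. Finally, the sums in (L4) have total expectation $O(\gamma t^2)$.

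Now exclude also the labels and the exceptional hosts of (L4). Let $R_1$ be the set of remaining hosts in $R$. Let $W_1$ be a set of $\lceil(1+2\varepsilon)t\rceil$ remaining hosts outside $R$.

\step{Step 4: Long lists.}
Each host in $W_1$ gets $L$ \emph{main} variables, whose values are blank rows. Each row outside $U$ gets $4L$ \emph{backup} variables, whose values are independent uniform hosts in $R_1$. Thus every variable determines a \emph{placement}, that is, a row together with a host.

Two main variables are \emph{adjacent} if their hosts form a big pair. An assignment is \emph{valid} if the rows of adjacent variables suit that pair, and variables at distance one or two have distinct rows. Choose a uniformly random valid assignment of the main variables, independently of the backups.

For a set $S$ of variables, let $S^+$ be the set of variables at distance at most two from it, so that $|S^+|\le L^3|S|$. Let $|S|$ be bounded, and condition on the values outside $S^+$. Assign the variables of $S^+\setminus S$ one at a time. By (L1), all valid assignments on $S$ have asymptotically the same number of extensions. Hence each valid assignment on $S$ has probability
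\begin{equation}\label{field}
(1+o(1))\prod_{\text{main}}t^{-1}\prod_{\text{backup}}|R_1|^{-1}\prod_{\text{adjacent}}p_{uv}^{-1}.
\end{equation}
We may therefore compute expected numbers of bounded configurations by adding one variable at a time, with these rules.

\begin{itemize}
\item The values of a new variable have total probability $1+o(1)$, and each has probability at most $t^{-1+o(1)}$.
\item The expected number of new variables with host $u$ is at most $9L\mu(u)$.
\item The expected number of new variables with host $u$ and a given row, adjacent to no earlier variable, is at most $9L\mu(u)/t$.
\end{itemize}

An \emph{$\cF$-conflict} is a set of variables, with distinct rows on one line, whose hosts form a member of $\cF$. Its variables are pairwise non-adjacent. Let $\bar n=L|W_1|/t$. Call a partial assignment good if the following hold, where $j$ is the size of the members of $\cF$.

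(G1) No two variables have the same placement. No two adjacent variables have a pair of rows counted in (L2). No nonempty set of pairwise non-adjacent variables, together with the label of at least one row of $U$, places a non-edge on a line.

(G2) Each row has at most $\bar n+L^{0.6}$ main variables.

(G3) Each variable lies in at most $Aa_\cF L^{j-1}$ $\cF$-conflicts.

(G4) Each set $S$ of between $2$ and $j-1$ variables, whose hosts have weight below $L^{-1/4}$, lies in at most $L^{j-|S|-1/5}$ $\cF$-conflicts.

(G5) For each set $T$ of $m$ rows, $1\le m\le L^{-0.38}t$, and each set $Y$ of $4m$ hosts in $R_1$, fewer than $Lm$ backups of $T$ have hosts in $Y$.

We apply Lemma~\ref{count} with $\beta=1+L^{-10}$. Suppose that adding a variable $v$ destroys goodness, and consider the first condition that fails. Put $h=\lfloor\sqrt L\rfloor$. The witnesses for (G1)--(G4) have at most $L$ variables, so $\beta^{|\omega^+|}\le2$ for them.

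For (G1), the violations containing $v$ are witnesses with $a_\omega=1$. Their total probability is $o(1)$, by \eqref{field} and (L2)--(L4).

For (G2), use sequences of $h$ further main variables in the row of $v$. At least $(\bar n+L^{0.6}/2)^h$ of them occur, and we take the reciprocal of this number as $a_\omega$. Their expected number is at most $(1+o(1))\bar n^h$, because variables in one row are non-adjacent. The contribution is at most $\exp(-L^{0.09})$.

For (G3) and (G4), some set $S$ lies in more conflicts than its bound $X$, and one of these conflicts contains $v$. By (G2), every variable outside $S$ lies in $O(L^{j-|S|-1})$ of them. So at least $(X/2)^h$ sequences of $h$ further conflicts, which together with the first are disjoint outside $S$, occur. We use these configurations as witnesses, with $a_\omega=(X/2)^{-h}$.

The expected number of choices for the first conflict and for $S$ is $O(L^r)$. If $|S|=1$, each further conflict has expected number at most $r!(9rL)^{j-1}A_0a_\cF+o(1)$. To see this, add first a variable adjacent to an earlier one, if there is one. Its row fixes the line. Conflicts with two such variables contribute $o(1)$. If $|S|\ge2$, the line is already fixed, and Step 2 gives the bound $O(\theta^{-1}L^{j-|S|-1/4})$. With $A=8\,r!(9r)^rA_0$, both bounds are at most $X/4$. The contribution is $O(L^r2^{-h})$.

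For (G5), take the violations as witnesses, with $a_\omega=1$. The backups are independent and $m/|R_1|=O(L^{-0.04})$. So the contribution is at most
\[
\sum_m\binom tm\binom{|R_1|}{4m}2^{4Lm}\Big(\frac{4\beta m}{|R_1|}\Big)^{Lm}\le\sum_{m\ge1}2^{-Lm}.
\]

The total is below $1-1/\beta$. Fix a good assignment, and let $L'=\lfloor(1+\varepsilon)L\rfloor$. The average number of main variables in a row is $\bar n\ge(1+2\varepsilon)L$. So by (G2), the set $T$ of rows outside $U$ with fewer than $L'$ of them has size at most $L^{-0.38}t$. Give every other row outside $U$ a list of $L'$ of its main placements.

Fewer than $4|T|$ hosts receive more than $L$ backups of $T$. By (G5), some row of $T$ has at least $3L$ backups at other hosts. Give it a list of $L'$ of these, remove it from $T$, and repeat. In the end every host is in at most $L$ lists.

By validity and (G1), it now suffices to choose one placement from each list, with distinct hosts and without a $\cB$-conflict. Indeed, if a big pair is placed on a line, then the other rows of that line lie in $U$ and complete it to an edge. Every other line meeting $U$ is covered by (G1) or lies in $U$.

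\step{Step 5: Short lists.}
Give each row outside $U$ exactly $D$ options, chosen independently and uniformly from its list. The columns are the sets of options with a common host. The forbidden transversals are the $\cB$-conflicts, and we retain only the lines that carry one. A \emph{link} is a pair of options with the same host in different rows. We require the following.

(H1) Each column has at most $(1-\varepsilon/4)D$ options, and each option lies in at most $4Aa_\cF D^{j-1}$ $\cF$-conflicts.

(H2) No line carries a $\cB$-conflict $B$ and a $\cK_j$-conflict not contained in $B$.

(H3) There is no cycle of at most $g$ retained lines.

(H4) There is no path of at most $g$ retained lines and links, possibly a single row, whose end rows contain two distinct options with a common host that is not the host of one of its links.

In (H3) and (H4) it is enough to consider cycles and paths in which only consecutive members meet, and meet in one row. We apply Lemma~\ref{count} with $\beta=1+1/D$. For (H1), use the witnesses from (G2) and (G3), with $h=\lfloor\sqrt D\rfloor$. The mean size of a column is at most $DL/L'\le(1-\varepsilon/2)D$, and the mean number of conflicts at an option is at most $Aa_\cF D^{j-1}$. Any two options lie in $O(D^{j-2})$ conflicts. So these witnesses contribute $\exp(-\Omega(\sqrt D))$.

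For (H2)--(H4) the witnesses are the violations, with one conflict specified on each line. Reveal a violation outwards from the given option. By (G3), each step has expected number $O_D(1)$. One step has expected number $O_D(L^{-1/5})$, as follows.

\begin{itemize}
\item In (H2), reveal $B$, and then the $\cK_j$-conflict. A proper subset of it of size at least two is known, after revealing at most two more options if necessary, and (G4) applies. If the given option lies outside $B$, reveal the two conflicts in the other order.
\item In (H3), the last line has two known rows. Reveal its options there and use (G4).
\item In (H4), the later of the two options must have a prescribed host. This has probability at most $1/L$ if the option is revealed alone. If it is revealed as part of a conflict, use (G4) for the at most $L$ placements of that host.
\end{itemize}

Thus these witnesses contribute $O_{D,g}(L^{-1/5})$, and (H1)--(H4) can all be satisfied.

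By (H3) and (H4) we have a system of girth greater than $g$. On each retained line that carries a $\cK_j$-conflict, take one as its kernel. This is allowed by (H2). The other lines carry only $\cL$-conflicts. By (H1), Lemma~\ref{girth} gives a solution, and hence an embedding of $F$.
\end{proof}

\section{Embedding with few non-edges}\label{s5}

In this section some pairs of hosts may lie in only one edge. They are protected by hyperstars.

\begin{proposition}\label{few}
Fix $c>0$, and let $1\le N=o(t)$. Suppose that $G$ has at most $Nt^{r-2}$ non-edges, and that
\[
t-1+cN<|V(G)|\le t+o(t).
\]
Let disjoint hyperstars in $G$ be given, each with at most $1/c$ vertices, and with at most $N$ vertices in total. Suppose that every pair not contained in a star edge lies in at least $ct^{r-2}$ edges, and that such a pair has weight $o(1)$ if it lies within one star. Then, for large $t$, $G$ contains every linear $r$-graph $F$ on $t$ vertices.
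\end{proposition}
\begin{proof}
We may assume that $F$ is a maximal linear $r$-graph. Its uncovered pairs contain no $K_r$. By Tur\'an's theorem, $\Omega(t)$ rows have degree $\Omega(t)$. Call these rows rich.

Let $\gamma=(N/t)^{1/3}$, and let $X$ consist of the star vertices and the hosts with $w(\{u\})\ge\gamma/t$. Then $|X|=O(N/\gamma)$, so $|X|^2/t=o(N)$. The \emph{units} are the stars and the other single hosts of $X$. We shall place most units and discard the others, losing fewer than $cN$ hosts on average.

Fix $\theta>0$ small in terms of $r,c$, and then $D$ large. A set is \emph{heavy} if its weight is at least $\theta$, and \emph{light} otherwise. By \eqref{dc}, the $j$-sets have total weight $O(Nt^{j-2})$. In particular there are $O(N)$ heavy pairs.

\step{Step 1: Placing the units.}
Take $D$ independent random \emph{copies} of each unit. A single host goes to a uniform row. The center of a star goes to a uniform rich row, and its edges go independently to uniform lines through that row, in random order. The placed vertices of the copies are called \emph{points}. Any $j$ points, at most two from each copy, occupy prescribed rows with probability $O(t^{-j})$.

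A set of points is \emph{aligned} if it occupies distinct rows of one line. It is \emph{transversal} if its points come from distinct units. Call a set \emph{regular} if it is transversal of size at least two, or is a pair in one copy that is not in a star edge. A regular $j$-set is aligned with probability $O(t^{2-j})$. So the aligned regular sets have expected total weight $O(N)$. The line of an aligned heavy pair that is not in a star edge is called \emph{special}.

Discard the units involved in any of the following configurations. In (1)--(3) we only consider sets using at most one copy of each unit.

(1) Two points on one row.

(2) An aligned triple, not within a star edge, that has two points in one copy or contains a heavy pair.

(3) Two disjoint heavy pairs whose special lines meet.

(4) Two distinct heavy aligned transversal sets of size at least three that use two common copies.

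Each of (1)--(3) costs an additional factor $O(1/t)$, so their expected number is $O(|X|^2/t)=o(N)$. In (4), either the sets share two points, and a further point lies on the line of one of them, or they share at most one point. In the latter case a second set of size $j$ has $O(|X|^{j-2})$ choices and costs a factor $O(t^{2-j})$. In both cases we gain a factor $|X|/t$, so (4) also loses $o(N)$ units on average.

For each row $i$, apply Lemma~\ref{mark} to the events that a light regular set is aligned on a line through $i$ without occupying $i$. Families using disjoint sets of copies are admissible. Here $\sum p_\omega w_\omega=O(N/t)$, and we take $A=1/\gamma$. Discard the units of all marked sets. Their expected number is $O(\gamma N)$.

Let the load of a copy be $\sum D^{1-|S|}$, over the heavy aligned transversal sets $S$ of size at least three that use it. The expected sum of the loads is at most $K_1DN$, with $K_1$ independent of $D$. Delete the copies of load greater than $4K_1/c^2$, and discard the units that lose more than half their copies. On average this loses at most $cN/2$ hosts. By (4) and Theorem~\ref{dp}, applied with $D/4$, we can choose one copy of each remaining unit so that no heavy transversal set of size at least three is aligned.

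From now on only the chosen points are considered. Every aligned set is regular or lies in a star edge. The lines through a row are otherwise disjoint, so the light regular sets at that row split into $O(1)$ admissible families, with a bound depending only on $r,c$. Their total weight is therefore
\begin{equation}\label{rowload}
O(\sqrt\theta)+o(1),
\end{equation}
again with a constant depending only on $r,c$.

\step{Step 2: Filling the special lines.}
By (2) and (3), the special lines have $r-2$ empty rows each, and these rows are all distinct. For each such line, choose independently a uniform edge of $G$ that contains its heavy pair and otherwise avoids $X$. Put its other hosts, called \emph{fillers}, on the empty rows in random order. Any $j$ fillers take prescribed values with probability $O(t^{-j})$. Whenever a unit is discarded below, we remove the fillers of its heavy pairs as well. The expected number of repeated fillers is $O(N^2/t)$, and we discard their units.

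Consider the sets $S$ of at least two hosts on a non-special line that include a filler. If $S_0$ is the part of $S$ in $X$, then $\E w(S)=O(w(S_0))$ by \eqref{dc}. We claim that these sets have expected total weight $o(N)$.

The sets with $|S_0|\le1$ contribute $O(N^2/t)$. If $|S_0|\ge2$, then $S_0$ is disjoint from the heavy pair of the filler, and the two lines meet. In Step 1 this has probability $O(t^{1-|S_0|})$, giving $O(N^2/t)$ again. The only exception is when $S_0$ lies in one copy together with a point of the heavy pair. There are $O(N)$ such cases, each of weight $o(1)$. This proves the claim.

Discard the units responsible for the fillers in each heavy set $S$ of this kind. For the light ones, apply Lemma~\ref{mark} at each row $i$, with $A=10$. The events specify the fillers of a set $S$ on a line through $i$, avoiding $i$, and families on distinct lines are admissible. By \eqref{rowload}, $\sum p_\omega w_\omega=O(\sqrt\theta)+o(1)$. Discard the units responsible for the marked sets. By the claim, these operations lose $o(N)$ hosts on average.

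Let $S_e$ be the set of hosts now on the line $e$. Every full line carries an edge of $G$. The lines through a row with $|S_e|\le1$ have total weight $O(N/t)$. Hence every empty row $i$ satisfies
\begin{equation}\label{rowfinal}
\sum_{e\ni i}w(S_e)=O(\sqrt\theta)+o(1),
\end{equation}
with a constant depending only on $r,c$.

\step{Step 3: The unplaced hosts.}
For an unplaced host $u\notin X$, put $m(u)=tw(\{u\})\le\gamma$. Note that $\sum_um(u)=O(N)$. We bound
\[
L_u=t^{-1}\sum_ew(S_e\cup\{u\}),
\]
where $e$ runs over the lines with an empty row. By \eqref{dc}, the lines with $|S_e|\le2$ contribute $O(m(u))=o(1)$. The other lines containing fillers contribute $o(N)$ in expectation to $\sum_uL_u$, by the claim in Step 2.

The remaining contribution is at most $L'_u=t^{-1}\sum_Sw(S\cup\{u\})$, over all aligned transversal sets $S$ of points in Step 1. We have $\E L'_u=O(m(u))$. Two such sets sharing at most one point are both aligned with probability at most a constant times the product of the two separate bounds $t^{2-|S|}$. The sets sharing at least two points with $S$ lie on its line, and they add a factor $O(1/t)$. Therefore
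\[
\E\sum_u(L'_u)^2=O\Big(\sum_u\big(m(u)^2+m(u)/t\big)\Big)=o(N).
\]
So we may discard all unplaced hosts with $L_u>\sqrt\theta$, at an expected loss of $o(N)$.

The total expected loss is less than $cN$. Hence in some outcome at least $t$ hosts remain. Choose as many remaining unplaced hosts as there are empty rows, and take a uniformly random bijection between them. There are $t-o(t)$ of each. The ways of completing a line to a non-edge have total probability $O(\sqrt\theta)+o(1)$ at each row, by \eqref{rowfinal}, and $O(L_u)$ at each host $u$. As $\theta$ is small, Lemma~\ref{lll}(2) completes the embedding.
\end{proof}

\section{Moving weights and the Lagrangian densities of linear hypergraphs}\label{s6}

Put $s=t-1$ and $b=\binom r2$. Throughout this section $\lambda(G)>\lambda(K_s^r)$, and we must show that $G$ contains $F$. Choose an optimal vector $x$ with minimal support $V$, and restrict $G$ to $V$. Then $|V|\ge t$.

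Let $X_1,X_2,\dots$ be independent vertices with distribution $x$. For a tuple $S$ of at most $r$ vertices, let $f(S)$ be the probability that $S$, together with $r-|S|$ random vertices, does not form an edge. Put $\phi(u,v)=1-f(u,v)$, so that $\phi(u,u)=0$. Then
\begin{equation}\label{delta}
\delta:=f(\emptyset)<1-\prod_{i=1}^{r-1}\Big(1-\frac is\Big)=\frac bs-\frac{2\binom r3+3\binom r4}{s^2}+O(s^{-3}),
\end{equation}
and $\delta<b/s$.

\begin{lemma}\label{move}
Every $v\in V$ has $f(v)=\delta$, and $\sqrt\phi$ is a metric on $V$.
\end{lemma}
\begin{proof}
The first statement is the eigenvalue equation on the simplex: all partial derivatives of the form at $x$ are equal. The Hessian is $\phi/(r-2)!$. If $u\ne v$ and $\phi(u,v)=0$, then moving the weight of $v$ to $u$ does not change the form. This contradicts the minimality of $V$.

For distinct $u,v,z$, put $a=\sqrt{\phi(v,z)}$ and $a'=\sqrt{\phi(u,v)}$. Move a small weight from $v$ to $u$ and $z$, in the ratio $a:a'$. The second-order change is nonpositive, so
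\[
aa'\phi(u,z)\le(a+a')\big(a\phi(u,v)+a'\phi(v,z)\big)=aa'(a+a')^2 .\qedhere
\]
\end{proof}

Fix a small $\varepsilon_0=\varepsilon_0(r)$. At \emph{scale} $\varepsilon\le\varepsilon_0$, two vertices are \emph{close} if $\phi(u,v)\le\varepsilon$. Let $d(v)$ be the total $x$-weight of the vertices close to $v$. By Lemma~\ref{move}, $d(v)\le2b/s$. Call $v$ \emph{thick} if $d(v)\ge1/(2s)$, and \emph{thin} otherwise. Define
\begin{gather*}
Q(\varepsilon)=s^2\E d(X_1),\qquad
\Gamma(\varepsilon)=s^2\E\big[\phi(X_1,X_2)\mathbf 1_{X_1,X_2\text{ close}}\big],\\
\Phi(\varepsilon)=s^2\,\PP(X_1,\dots,X_r\text{ form a non-edge with no close pair}).
\end{gather*}
Then $\Gamma(\varepsilon)\le2b\varepsilon s$. For $\varepsilon'<\varepsilon$, the pairs with $\varepsilon'<\phi\le\varepsilon$ show that $\Phi(\varepsilon')\ge(Q(\varepsilon)-Q(\varepsilon'))/2$. Hence
\begin{equation}\label{scale}
\Gamma(\varepsilon)\le\Gamma(\varepsilon')+2\varepsilon\Phi(\varepsilon').
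\end{equation}
Let $\Delta$ be the probability that $X_1,X_2,X_3$ are pairwise close. By inclusion and exclusion over the close pairs among $X_1,\dots,X_r$,
\begin{equation}\label{ie}
\delta\ge\frac{\Phi+bQ-b\Gamma}{s^2}-3\binom r3\E d(X_1)^2+\binom r3\Delta-3\binom r4\frac{Q^2}{s^4}-O(s^{-3}).
\end{equation}

We say that an event is \emph{overwhelming} if it fails with probability $t^{-\omega(1)}$. The next lemma is a weighted form of the Caro--Wei argument (see \cite{AS}).

\begin{lemma}\label{sample}
At each fixed scale there is a random set $I$ of at most $\lceil t^{1.1}\rceil$ vertices, no two of them close, with the following properties. Here $c_0=c_0(r)>0$.

(1) $\E|I|\ge2s-Q+c_0s\,\E(sd(X_1)-1)^2-o(1)$.

(2) $\PP(S\subseteq I)\le\prod_{v\in S}3rsx_v$ whenever $|S|\le r$.

(3) Let $P$ be a fixed set of at most $t$ vertices. Overwhelmingly, $|I|\le7s$, and every pair in $I\cup P$ satisfies the following. If $\phi\ge\eta$, for a fixed $\eta>0$, then it has $\Omega(t^{r-2})$ completions to an edge by vertices of $I$. If $f=o(1)$, then it has $o(t^{r-2})$ completions to a non-edge by vertices of $I$.
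\end{lemma}
\begin{proof}
Let $n=\lceil t^{1.1}\rceil$. For $i\le n$, put $X_i$ into $I$ if no earlier term is close to it, and either $i\le4s$ or $X_i$ is thick. Then
\[
\PP(v\in I)=x_v\big(1-(1-d(v))^{n_v}\big)/d(v),
\]
where $n_v=n$ for thick $v$ and $n_v=4s$ for thin $v$. Put $a=sd(v)$. For a suitable $c_0$, the function $2-a+c_0(a-1)^2$ is at most $1/a$ on $[1/2,2b]$, and at most $(1-e^{-4a})/a$ on $(0,1/2]$. This gives (1).

The probability that the vertices $v\in S$ enter $I$ at specified times $i_v$ is at most $\prod x_v(1-d(v))^{\max(i_v-r,0)/r}$. Summing over the times gives (2).

For (3), first let $Z$ be a fixed set. If $x(Z)\ge\eta$, each of the first $\eta s/(5b)$ terms enters $I\cap Z$ with conditional probability at least $\eta/2$. So $|I\cap Z|=\Omega(t)$ overwhelmingly.

Let $U_i$ be the weight of the thick vertices of $Z$ close to none of $X_1,\dots,X_i$. Then $\E U_i\le x(Z)(1-1/(2s))^i$, and one term changes $U_i$ by at most $2b/s$. So overwhelmingly $U_i\le\E U_i+t^{-1/4}$ for all $i$. Now Azuma's inequality shows that at most $2sx(Z)+o(t)$ thick vertices enter $I\cap Z$. Adding the first $4s$ terms gives $|I\cap Z|\le6sx(Z)+o(t)$.

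Both bounds persist after conditioning on at most $r$ terms. They therefore hold simultaneously for polynomially many sets $Z$, each defined by at most $r$ vertices from $P\cup\{X_1,\dots,X_n\}$. If $1-f(S)\ge\eta$, the vertices $z$ with $1-f(S,z)\ge\eta/2$ have weight at least $\eta/2$. If $f(S)\le a$, those with $f(S,z)\ge\sqrt a$ have weight at most $\sqrt a$. Extending a pair one vertex at a time proves (3).
\end{proof}

Call a set $P$ \emph{sparse} if
\[
\sum_{S\subseteq P,\ |S|=j}f(S)\le r^2|P|s^{j-2}\qquad(1\le j\le r).
\]
Put $\varepsilon_1=\varepsilon_0/100$ and $\varepsilon_2=\varepsilon_0/10^4$.

\begin{lemma}\label{stars}
Suppose that $1/3\le\Gamma=\Gamma(\varepsilon_1)=o(s)$. Then $G$ contains disjoint hyperstars of size $O_r(1)$, with $\lceil3\Gamma\rceil$ edges in total, whose vertex set $P$ is sparse. Each star edge contains a pair that is close at scale $\varepsilon_1$. Every pair of $P$ not in a star edge has $f\le1/2$, and has $f=o(1)$ if it lies within one star.
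\end{lemma}
\begin{proof}
We work at scale $\varepsilon_1$ and build $P$ greedily. Always $|P|\le6r\Gamma$. For $0<a\le1/2$, call $v$ \emph{$a$-blocked} if, for some $2\le j\le r$, the sum of $f(S,v)$ over the $(j-1)$-sets $S\subseteq P$ is at least $as^{j-2}$. While $P$ is sparse, the $a$-blocked vertices have weight at most $r^3|P|/(as)$. Adding at most $r$ vertices that are not $\frac12$-blocked preserves sparseness.

Let $h(z)$ be $s$ times the probability that $X_1,X_2$ are close and form an edge with $z$ and $r-3$ random vertices. Then $h\le2b$ and $\E h(X_1)=\Gamma/s$. Let $Z=\{z:h(z)>\sigma\}$, for a small $\sigma=\sigma(r)$.

Suppose that $x(Z)\ge\Gamma/(4brs)$. Choose $\lceil\Gamma/(8br^4)\rceil$ centers from $Z$ in turn, none of them $\frac12$-blocked when chosen. Distribute the required edges evenly among them, and put $a=\sqrt{\Gamma/s}$. The tuples counted by $h(z)$ have probability greater than $\sigma/s$. Those with an $a$-blocked vertex other than $z$ have probability $O(|P|/(as^2))=o(1/s)$. So each edge can be added using vertices that are not $a$-blocked.

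Otherwise, consider the edges $(X_1,\dots,X_r)$ with $X_1,X_2$ close and $X_3,\dots,X_r\notin Z$. They have probability at least $\Gamma/(2s^2)$. Those containing a $\frac12$-blocked vertex have probability at most
\[
\frac{2r^3|P|}{s}\cdot\frac{r\sigma+4b\varepsilon_1}{s}<\frac{\Gamma}{2s^2}.
\]
So we can add the required edges one by one, each as a star of its own.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that there are counterexamples with $t\to\infty$. We pass to subsequences when needed. By Lemma~\ref{sample}(2), $I$ spans $O(t^{r-1})$ non-edges in expectation. If $\E|I|\ge(1+\eta)s$ at some fixed scale, then some outcome of $I$ satisfies the hypotheses of Proposition~\ref{spare}. So $\E|I|\le s+o(s)$ at every fixed scale, and hence $Q\ge s-o(s)$.

By \eqref{delta} and \eqref{ie}, $Q+\Phi/b\le s+\Gamma+O(1)$. Thus $\Phi(\varepsilon')\le2b^2\varepsilon's+o(s)$ for every fixed $\varepsilon'$. Letting $\varepsilon'$ be small in \eqref{scale}, we get $\Gamma=o(s)$ at every scale. Then $Q=s+o(s)$, and Lemma~\ref{sample}(1) gives $s^2\E d(X_1)^2\to1$.

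If $X_1$ is close to $X_2$ and $X_3$, but these two are not close, then one of the first two pairs has $\phi>\varepsilon/4$, by Lemma~\ref{move}. This has probability $O(\Gamma/(\varepsilon s^3))$, so $s^2\Delta\to1$. The second-order terms in \eqref{delta} and \eqref{ie} now cancel. Writing $J=Q+\Phi/(2b)-s$, we obtain
\begin{equation}\label{J}
J+\Phi/(2b)\le\Gamma+o(1).
\end{equation}

We next choose a scale $\varepsilon$ and a sparse set $P$, in three cases.

\emph{Case 1: $J(\varepsilon_1)>1/2$.} By \eqref{J}, $\Gamma(\varepsilon_1)\ge1/3$ and $\Phi(\varepsilon_1)\le2b\Gamma(\varepsilon_1)$. By \eqref{scale} and \eqref{J}, $J(\varepsilon_0)\le2\Gamma(\varepsilon_1)+o(1)$. Take $\varepsilon=\varepsilon_0$ and the stars of Lemma~\ref{stars}.

\emph{Case 2: $J(\varepsilon_1)\le1/2$, and two distinct vertices are close at scale $\varepsilon_2$.} Take $\varepsilon=\varepsilon_1$, and let $P$ be one edge containing them, regarded as a star.

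\emph{Case 3: no two distinct vertices are close at scale $\varepsilon_2$.} Take $\varepsilon=\varepsilon_2$, so that $\Gamma=0$ and $J\le o(1)$. Let $P$ consist of one thin vertex if there is one, and be empty otherwise. There are no stars.

Let $I$ be the random set at scale $\varepsilon$. Form $W$ by deleting from $I$ all vertices within distance $\sqrt\varepsilon/10$ of $P$ in the metric $\sqrt\phi$, and then adding $P$. Let $N=|P|+B/t^{r-2}$, where $B$ is the number of non-edges in $I\cup P$. By Lemma~\ref{sample}(2) and sparseness, $\E N=O_r(\Phi+|P|)$. So for a small $c=c(r)>0$,
\begin{equation}\label{gain}
\E(|W|-cN)\ge s-J+\E(|W|-|I|)-\frac{|P|}{10r}-o(1).
\end{equation}

By the triangle inequality, each vertex of $P$ deletes at most one vertex of $I$. The close pair in a star edge also deletes at most one in total. Thus, with $p$ star edges, $|W|\ge|I|+p$ and $|P|\le rp$. In Cases 1 and 2 the right side of \eqref{gain} therefore exceeds $s+1/10$. In Case 3, a thin vertex $v$ misses $I$ with probability $(1-x_v)^{4s}>0.13$, so the right side exceeds $s+1/20$. In these situations some outcome satisfies Lemma~\ref{sample}(3) and $|W|>s+cN$.

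In Case 3 with no thin vertex, $W=V$ overwhelmingly, and some such outcome has $|W|>s-1/2+cN$. Since $|V|\ge s+1$, it follows that $|W|>s+cN/2$. So in all cases we have an outcome satisfying Lemma~\ref{sample}(3) with
\[
|W|>s+c(N+1)/4 .
\]

In particular $N=O(t)$. If $|I|\ge(1+\eta)t$ for a fixed $\eta>0$, then Proposition~\ref{spare} applies to $G[I]$. Otherwise $|W|\le t+o(t)$ and $N=o(t)$. Every pair of $W$ not in a star edge has $\phi>\varepsilon/100$, and $W$ differs from $I$ in $o(t)$ vertices. So Lemma~\ref{sample}(3) shows that Proposition~\ref{few} applies to $G[W]$, with $N+1$ in place of $N$ and a smaller constant $c$. In both cases $G$ contains $F$, a contradiction.

Hence $\pi_\lambda(F)\le r!\lambda(K_{t-1}^r)$ for large $t$. Equality holds because $K_{t-1}^r$ is $F$-free.
\end{proof}

\section{Tur\'an densities and spectral radii for Steiner systems}

\begin{proof}[Proof of Theorem~\ref{steiner}]
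Let $x\ge0$ attain the spectral radius, with $\|x\|_r=1$. By Theorem~\ref{main} and H\"older's inequality,
\[
\frac{\rho(G)}r=\sum_{e\in E(G)}x^e\le\lambda(G)\|x\|_1^r\le\binom{t-1}{r}\frac{n^{r-1}}{(t-1)^r}.
\]
The constant vector gives $|E(G)|\le n\rho(G)/r$.

If $t-1$ divides $n$, take $t-1$ classes of equal size, and let the edges be all $r$-sets with at most one vertex in each class. Among any $t$ vertices, two lie in the same class, and no edge contains both. Every pair of vertices of $F$ lies in an edge, so this $r$-graph is $F$-free. Its number of edges equals the upper bound.

It follows that $\pi(F)=\pi_\lambda(F)$. Finally, $PG_m(q)$ is a Steiner system with $r=q+1$ and $t-1=q+q^2+\dots+q^m$.
\end{proof}

The same argument applies to the affine geometries $AG_m(q)$ with $q\ge3$ and $m$ large. Our proof gives no useful estimate for $t_0(r)$, and we do not know the least $m$ from which the formula for $\pi(PG_m(q))$ holds.

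\medskip
\noindent\textbf{Correction.} In Step 1 of the proof of Lemma~\ref{girth}, the bound for the column should read simply $1-\varepsilon/2$; the extra symbol there is a misprint.

\end{document}
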